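\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dint}{{\rm d}}
\newcommand{\eee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ind}{\mathbf 1}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Cutting Brownian paths by smooth curves]{Cutting Planar Brownian Paths by Smooth Curves:\\ An Integral Test and Separation Probabilities}
\author{Claude}
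\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how smooth a curve can be if it separates the past of a planar Brownian motion from its future. For every concave modulus of continuity $\omega$, such curves of class $C^{1,\omega}$ exist if and only if
\[
\sum_{k=1}^\infty\frac1k\exp\Bigl(-\lambda\sum_{j=1}^k\omega(2^{-j})\Bigr)<\infty
\qquad\text{for some }\lambda>0.
\]
Thus a Brownian path can be cut by a $C^1$ curve, but by no curve with a H\"older or Dini continuous tangent. The borderline modulus is $1/(\log(1/r)\log\log(1/r))$. The case $\omega=0$ is the theorem of Bass and Burdzy that cut lines do not exist.

We also consider centered, genuinely planar random walks with a finite moment of order greater than two. The probability that an $n$-step trajectory splits into an initial and a final piece with disjoint convex hulls is shown to be of order $1/\log\log n$.
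\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $W=(W_t)_{t\ge0}$ be a standard Brownian motion in $\R^2=\mathbb C$, and write $W[a,b]:=\{W_t:a\le t\le b\}$. A \emph{modulus} is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. A \emph{$C^{1,\omega}$-graph} is a rigid image of the graph of a differentiable function $\phi:\R\to\R$ such that, for some $K<\infty$,
\begin{equation}\label{eq:class}
|\phi'(x)-\phi'(y)|\le K\omega(|x-y|),\qquad x,y\in\R.
\end{equation}
We call $t>0$ an \emph{$\omega$-cut time} if there are $h\in(0,t]$ and a $C^{1,\omega}$-graph through $W_t$ such that $W[t-h,t]$ and $W[t,t+h]$ lie in opposite closed sides of this graph. The graph, its orientation and the constant $K$ may all depend on the path. Since the definition is local, nothing is lost by using graphs in place of general curves.

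\medskip
Linear Brownian motion has no points of increase, by a theorem of Dvoretzky, Erd\H os and Kakutani~\cite{DEK}. Hence no line of a prescribed direction cuts $W$. Taylor~\cite[Problem~8]{Taylor} asked whether a line of some random direction can do so. The negative answer is the subject of the memoir of Bass and Burdzy~\cite{BB}, which also reports Pemantle's result that cut planes exist in dimension three. In the opposite direction, Burdzy~\cite{Burdzy} proved that planar paths have cut points, and that past and future can even be separated by a Lipschitz graph. The cut points are now known to form a set of dimension $3/4$; see \cite{Lawler,LSW}.

These results leave a gap between Lipschitz graphs and straight lines. To our knowledge, it has not been decided whether a $C^1$ curve, or a $C^2$ curve, can cut the path. In this paper we close the gap by a necessary and sufficient condition on $\omega$. The same arguments give the order of the probability that a planar random walk is cut by a line.

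\subsection{An integral test for cutting curves}
For a modulus $\omega$, put
\[
A_k:=\sum_{j=1}^k\omega(2^{-j}),\qquad k\ge1.
\]

\begin{theorem}[Smoothness of cutting curves]\label{thm:curves}
Let $\omega$ be a modulus, and consider the condition
\begin{equation}\label{eq:test}
\sum_{k=1}^\infty\frac{\eee^{-\lambda A_k}}k<\infty\qquad\text{for some }\lambda>0.
\end{equation}
\begin{enumerate}
\item[(i)] If \eqref{eq:test} fails, then almost surely there are no $\omega$-cut times.
\item[(ii)] If \eqref{eq:test} holds, then the $\omega$-cut times are almost surely dense in $(0,\infty)$. Moreover, with positive probability there are $t\in[1/3,2/3]$ and a $C^{1,\omega}$-graph which meets $W[0,1]$ only in the point $W_t$ and has $W[0,t]$ and $W[t,1]$ on opposite sides.
\end{enumerate}
\end{theorem}

We prove part~(i) in Subsection~\ref{subsec:upper} and part~(ii) in Subsection~\ref{subsec:existence}. The test singles out the modulus which, for small $r$, equals
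\[
\omega_*(r):=\frac1{\log(1/r)\,\log\log(1/r)}.
\]

\begin{corollary}[The borderline modulus]\label{cor:border}
Almost surely, $\omega_*$-cut times exist. In particular, a planar Brownian path can be cut by a $C^1$ curve. If $\omega(r)=o(\omega_*(r))$ as $r\downarrow0$, then almost surely there are no $\omega$-cut times.
\end{corollary}

Indeed, for $\omega_*$ the sum $A_k$ is of order $\log\log k$, so \eqref{eq:test} holds for large $\lambda$. In the second case $A_k=o(\log\log k)$, and the terms of the series eventually exceed $1/(k\log k)$.

\begin{example}[H\"older and Dini moduli]
If $\int_0^1\omega(r)r^{-1}\dint r<\infty$, then $(A_k)$ is bounded and \eqref{eq:test} fails. Taking $\omega(r)=r^{1/m}$ for $m=1,2,\ldots$, we see that almost surely no curve with a H\"older continuous tangent cuts the path, even locally. This covers all circles and all $C^2$ curves at once. The Dini condition is not the dividing line: a modulus equal to $\omega_*(r)/\log\log\log(1/r)$ near zero violates it and still admits no cut times.
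\end{example}

\subsection{Separation probabilities for random walks}
Let $S_0=0$ and $S_k=\xi_1+\dots+\xi_k$, where the $\xi_i$ are independent and identically distributed in $\R^2$. Define the \emph{separation probability}
\[
s_n:=\Pp\bigl(\conv\{S_0,\ldots,S_k\}\cap\conv\{S_{k+1},\ldots,S_n\}=\varnothing\text{ for some }0\le k<n\bigr).
\]
Peres~\cite{Peres} showed that a symmetric walk on the line has a point of increase with probability of order $1/\log n$. The next theorem is a planar counterpart. It applies, for example, to the simple random walk on $\mathbb Z^2$.

\begin{theorem}[Separation of past and future hulls]\label{thm:walk}
Suppose that $\xi_1$ has mean zero, a nonsingular covariance matrix, and $\Ee|\xi_1|^\gamma<\infty$ for some $\gamma>2$. There are $0<c<C<\infty$, depending on the law of $\xi_1$, such that for all sufficiently large $n$,
\[
\frac c{\log\log n}\le s_n\le\frac C{\log\log n}.
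\]
\end{theorem}

The two bounds are established in Subsections~\ref{subsec:upper} and~\ref{subsec:walklower}. We do not determine whether $s_n\log\log n$ converges.

\subsection{Connection with Gaussian-point absorption and organization of the paper}
Kabluchko~\cite{K} proved that the convex hulls of two independent planar Brownian motions, started at distance one, remain disjoint until time $T$ with probability of order $T^{-1}\log T$. This corresponds to splitting one path at a \emph{fixed} time. Summed over all splitting times, the estimate diverges logarithmically, so it does not decide the questions above.

What we take from \cite{K} and its companion~\cite{KOU} is the method. There, a prescribed point is replaced by a Gaussian one, which turns the rescaled path into a stationary Ornstein--Uhlenbeck process. The randomization is then removed by monotonicity, and Gaussian translation estimates are used to gain room. We apply the first device in Lemma~\ref{lem:OU}, to domains that are no longer cones. We apply the second in Proposition~\ref{prop:key}, with one translation on each dyadic scale, to turn a cut along an unknown curve into an approximate cut along a prescribed line.

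Some classical ideas also enter. Decomposing at the first cut and counting later ones is the approach of \cite{Peres} on the line. Correlations between cuts in different directions are central to~\cite{BB}. The eigenvalue bound in Lemma~\ref{lem:OU} is a parabolic form of Carleman's method~\cite{Carleman}. No result of \cite{BB} is used.

Section~\ref{sec:translation} contains the non-existence proof and the upper bound on $s_n$. Section~\ref{sec:twisted} estimates survival probabilities in twisted half-planes. Section~\ref{sec:second} combines these estimates in a second-moment argument. Throughout, $c$ and $C$ are positive constants that may change from line to line, and $x\asymp y$ means $cy\le x\le Cy$.

\section{Gaussian translations and non-existence of cuts}\label{sec:translation}

In this section $W$ is extended to a two-sided Brownian motion. All events depend only on increments, so paths are considered up to additive constants.

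\subsection{Approximate cuts and oscillations}
Fix a modulus $\omega\le1/4$ and a number $\varepsilon\in[0,1)$, and put $\psi(r):=\varepsilon+r\omega(r)$. By concavity of $\omega$, the function $\psi$ is Lipschitz with constant $1/2$. For a unit vector $u$, let
\[
\mathcal R_u:=\{z\in\R^2:\langle u,z\rangle\ge-\psi(|z|)\}.
\]
We call $(t,u)$ a \emph{cut} of a continuous path $w$ if
\[
\sgn(s-t)(w_s-w_t)\in\mathcal R_u\qquad\text{for all }s\in[0,1].
\]
The set of cuts is closed. Let $\tau(w)$ be the least $t\in[0,1/2]$ that occurs in a cut, with $\tau(w):=\infty$ if there is none.

Two properties of $\mathcal R_u$ will be needed. Let $v$ be a unit vector with $|u-v|\le1/k$, where $k\ge2$, and let $v^\perp$ be a unit vector orthogonal to $v$. Since $\langle u,v\rangle\ge7/8$,
\begin{equation}\label{eq:monotone}
\mathcal R_u+xv\subseteq\mathcal R_u,\qquad x\ge0.
\end{equation}
Moreover, with $\Psi_k(r):=3r(1/k+\omega(r))\le3r$,
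\begin{equation}\label{eq:deficit}
xv+yv^\perp\in\mathcal R_u\quad\Longrightarrow\quad x\ge-\Psi_k(|y|)-3\varepsilon.
\end{equation}
Indeed, if $x<0$, then $\frac78|x|\le|y|/k+\psi(|y|)+\frac12|x|$.

Write $\osc(w;I)$ for the diameter of $w(I)$, and put
\[
r_j:=2^{-j},\qquad m_j:=4^{-j},\qquad I_j(t):=[t-m_j,t+m_j],\qquad o_j(t):=\osc(w;I_j(t))/r_j.
\]

\begin{lemma}[Oscillations across scales]\label{lem:osc}
There is an absolute constant $M\ge1$ such that, for the Brownian path and every $k\ge1$,
\[
\Pp\Bigl(\sup_{t\in[0,1]}\sum_{j=0}^ko_j(t)^2>Mk\Bigr)\le\eee^{-k}.
\]
\end{lemma}

\begin{proof}
Every $t\in[0,1]$ is within $m_k$ of one of the $4^k+1$ points $t_0\in m_k\mathbb Z\cap[0,1]$, and then $o_j(t)\le2o_{j-1}(t_0)$ for $0\le j\le k$. Fix $t_0$. For $i\ge-1$, let $r_i\zeta_i$ be the sum of the oscillations of $W$ on the two components of $I_i(t_0)\setminus I_{i+1}(t_0)$. The $\zeta_i$ are independent and identically distributed, and $\kappa:=\Ee\eee^{b\zeta_0^2}<\infty$ for some $b>0$.

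We have $o_j(t_0)\le\sum_{i\ge j}2^{j-i}\zeta_i$, and hence $o_j(t_0)^2\le2\sum_{i\ge j}2^{j-i}\zeta_i^2$. Consequently,
\[
\sum_{j=-1}^{k-1}o_j(t_0)^2\le4\sum_{i\ge-1}c_i\zeta_i^2,\qquad\text{where }0\le c_i\le1\text{ and }\sum_ic_i=k+1.
\]
Jensen's inequality gives $\Ee\exp(b\sum_ic_i\zeta_i^2)\le\kappa^{k+1}$. The probability in the lemma is therefore at most $(4^k+1)\kappa^{k+1}\eee^{-bMk/16}$, and it suffices to take $M$ large.
\end{proof}

\subsection{From a random curve to a prescribed line}

\begin{proposition}[Upper bound for the probability of a cut]\label{prop:key}
Suppose that $p:=\Pp(\tau(W)<\infty)>0$. Put $k_0:=\lceil\log(4/p)\rceil$, $L:=\log_2(1/\varepsilon)\in(0,\infty]$, and
\[
\overline\omega_j:=\omega\bigl(r_j\sqrt{M(k_0+j)}\bigr),\qquad B_k:=k_0\overline\omega_0+\sum_{j=0}^k\overline\omega_j.
\]
Then, with an absolute constant $C$,
\begin{equation}\label{eq:key}
p\sum_{i:\ 2k_0\le2^i\le L}\exp(-CB_{2^i})\le C.
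\end{equation}
\end{proposition}

\begin{proof}
Let $\Omega_0$ be the set of paths such that $\sum_{j=0}^ko_j(t)^2\le Mk$ for all $k\ge k_0$ and $t\in[0,1]$. By Lemma~\ref{lem:osc},
\begin{equation}\label{eq:half}
\Pp(W\in\Omega_0,\ \tau(W)<\infty)\ge p-2\eee^{-k_0}\ge p/2.
\end{equation}
Put $\Lambda:=8\sqrt M$. Until the last step we fix a time $t\in(0,1)$ and a unit vector $v$, and we abbreviate $I_j:=I_j(t)$ and $T_j:=I_j\setminus I_{j+1}$. The index $k$ ranges over a finite set of integers with $k_0\le k\le L$, so that $k\ge2$ and $\varepsilon\le r_k$. Choose $\delta>0$ smaller than all these $r_k$.

Let $G_k=G_k(t,v)$ be the set of paths $w\in\Omega_0$ such that
\begin{itemize}
\item $t-3m_k\le\tau(w)\le t-2m_k$;
\item $(\tau(w),u)$ is a cut of $w$ for some $u$ with $|u-v|\le1/k$;
\item $\osc(w;I_{k-1})\le\Lambda r_k$.
\end{itemize}
Write $W=Xv+Yv^\perp$, and consider the event
\[
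\mathcal V:=\{\sgn(s-t)(X_s-X_t)\ge-\delta\text{ for all }s\in[0,1]\}.
\]
The reflection principle gives $\Pp(\mathcal V)\le\delta^2/\sqrt{t(1-t)}$. From each $G_k$ we shall build a subevent $E_k$ of $\mathcal V$, in such a way that these subevents have bounded overlap.

\medskip
\emph{The modified paths.}
Put $d_j:=\osc(Y;I_j)$. Let $h^k$ be a continuous nondecreasing function that is constant on $I_k$ and on each component of $\R\setminus I_1$, and is affine with increment
\[
b_{k,j}:=\Psi_k(d_{j-1})-\Psi_k(d_j)+180\Lambda r_k\ind_{\{j=k-1\}}
\]
on each of the two components of $T_j$, for $1\le j\le k-1$. It depends only on $Y$.

Let $\widetilde X$ be a copy of $X$ independent of $W$. Define $X^k$ to have the increments of $\widetilde X$ on $I_k$ and those of $X-h^k$ outside $I_k$. Put $W^k:=X^kv+Yv^\perp$.

Let $N_k$ be the event that $\sgn(s-t)(X_s-X_t)$ lies in $[-\delta,7\Lambda r_k]$ for all $s\in I_k$ and is at least $5\Lambda r_k$ at both endpoints of $I_k$. Finally, set
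\[
E_k:=N_k\cap\{W^k\in G_k\}.
\]

\medskip
\emph{The cost of the translation.}
For $0<x\le1$, a standard linear Brownian motion stays above $-x$ on $[0,1]$ and ends above $6\Lambda$ with probability $\Pp(6\Lambda\le N(0,1)\le6\Lambda+2x)\ge cx$. So it hits $6\Lambda$ before $-x$ and before time $1$ with probability at least $cx$. It then stays within $\Lambda$ of this level for one unit of time with probability at least $c$. Applying this on both sides of $t$ gives $\Pp(N_k)\ge c\delta^2/m_k$.

The path $W^k$ is independent of $N_k$ and has the law of $W-h^kv$. By the Cameron--Martin formula, applied conditionally on $Y$,
\[
\Pp(W^k\in G_k)=\Ee\Bigl[\exp\Bigl(-\int(h^k)'\,\dint X-\frac12\int(h^k)'(s)^2\,\dint s\Bigr);\ W\in G_k\Bigr].
\]
Each component of $T_j$ has length $3m_j/4$. Hence, with $o_j=o_j(t)$, the exponent has absolute value at most
\begin{equation}\label{eq:exponent}
\frac83\sum_{j=1}^{k-1}\frac{b_{k,j}}{r_j}\,o_j+\frac43\sum_{j=1}^{k-1}\Bigl(\frac{b_{k,j}}{r_j}\Bigr)^2.
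\end{equation}
Suppose that $W\in G_k$. Then $\sum_{i=0}^jo_i^2\le M(k_0+j)$ for all $j\ge0$, and in particular $\omega(d_j)\le\overline\omega_j$. With $e_j:=1/k+\overline\omega_j\le1$, we have
\[
\frac{b_{k,j}}{r_j}\le6e_{j-1}o_{j-1}+90\Lambda\ind_{\{j=k-1\}},\qquad o_j\le2o_{j-1},\qquad o_{k-1}\le\Lambda.
\]
Thus \eqref{eq:exponent} is at most $C+C\sum_{j=0}^ke_jo_j^2$. The sequence $(\overline\omega_j)$ is nonincreasing, so summation by parts gives $\sum_{j=0}^ke_jo_j^2\le M+MB_k$. We conclude that
\begin{equation}\label{eq:cost}
\Pp(E_k)\ge c\,\delta^2m_k^{-1}\eee^{-CB_k}\,\Pp(W\in G_k).
\end{equation}

\medskip
\emph{The inclusion $E_k\subseteq\mathcal V$.}
Assume that $E_k$ occurs, put $\tau_k:=\tau(W^k)\in I_{k-1}$, and let $s\in[0,1]$. For $s\in I_k$, the required inequality is part of $N_k$. Otherwise $s\in T_j$ for some $0\le j\le k-1$. Let $\sigma:=\sgn(s-t)$ and $t':=t+\sigma m_k$. Then
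\[
\sigma(X_s-X_t)\ge5\Lambda r_k+\sigma(X^k_s-X^k_{t'})+|h^k_s-h^k_{t'}|.
\]
If $j=k-1$, the middle term is at least $-\Lambda r_k$, and we are done.

If $j\le k-2$, then $\sgn(s-\tau_k)=\sigma$ and $|Y_s-Y_{\tau_k}|\le d_j$. By \eqref{eq:deficit}, the middle term is at least $-\Psi_k(d_j)-3\varepsilon-\Lambda r_k$. The last term is at least
\[
\sum_{i=j+1}^{k-1}b_{k,i}\ge\Psi_k(d_j)-\Psi_k(d_{k-1})\ge\Psi_k(d_j)-3\Lambda r_k.
\]
Hence $\sigma(X_s-X_t)\ge\Lambda r_k-3\varepsilon\ge0$.

\medskip
\emph{Bounded overlap.}
We claim that $E_k\cap E_l=\varnothing$ for $l\ge k+4$. Suppose that both events occur, and write $W^l=W^k+\Delta v$, where $\Delta:=X^l-X^k$. Outside $I_k$, the function $\Delta$ has the increments of $h^k-h^l$. For $1\le j\le k-1$,
\[
b_{k,j}-b_{l,j}=3\Bigl(\frac1k-\frac1l\Bigr)(d_{j-1}-d_j)+180\Lambda r_k\ind_{\{j=k-1\}}\ge0.
\]
So $\Delta$ is nondecreasing on each component of $\R\setminus I_k$. The interval $[\tau_k,t-m_k]$ covers at least one third of a component of $T_{k-1}$, and therefore
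\[
\Delta_{t-m_k}-\Delta_{\tau_k}\ge60\Lambda r_k.
\]
On each component of $I_k\setminus I_l$, the oscillation of $X$ is at most $14\Lambda r_k$, and that of $h^l$ is at most $\Psi_l(d_{k-1})+180\Lambda r_l$. Adding the oscillations of $X^k$ on $I_k$ and of $X^l$ on $I_l$, and using $r_l\le r_k/16$, we obtain
\[
\osc(\Delta;I_k)\le2(14\Lambda r_k+3\Lambda r_k+180\Lambda r_l)+\Lambda r_k+\Lambda r_l<60\Lambda r_k.
\]
It follows that $\sgn(s-\tau_k)(\Delta_s-\Delta_{\tau_k})\ge0$ for all $s$. By \eqref{eq:monotone}, the cut $(\tau_k,u)$ of $W^k$ is also a cut of $W^l$. Thus
\[
\tau(W^l)\le\tau_k\le t-2m_k<t-3m_l,
\]
which contradicts $W^l\in G_l$.

\medskip
\emph{Averaging over the time and the direction.}
The last two steps give $\sum_k\Pp(E_k)\le4\Pp(\mathcal V)$. Insert \eqref{eq:cost}, cancel $\delta^2$, and let the finite set of indices increase. The result is
\begin{equation}\label{eq:pointwise}
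\sum_{k_0\le k\le L}m_k^{-1}\eee^{-CB_k}\,\Pp\bigl(W\in G_k(t,v)\bigr)\le\frac C{\sqrt{t(1-t)}}.
\end{equation}
We integrate this over $t\in(0,1)$ and over the uniform distribution of $v$ on the unit circle.

Consider a path in $\Omega_0$ with $\tau<\infty$, and call $k$ \emph{good} if $o_{k-2}(\tau)\le\Lambda/4$. Every $t\in[\tau+2m_k,\tau+3m_k]$ belongs to $(0,1)$ and satisfies $I_{k-1}(t)\subseteq I_{k-2}(\tau)$. Hence, for good $k$, the path belongs to $G_k(t,v)$ for a set of pairs $(t,v)$ of measure at least $m_k/(\pi k)$. Therefore
\[
\Ee\Bigl[\sum_{k_0\le k\le L,\ k\text{ good}}\frac{\eee^{-CB_k}}k;\ W\in\Omega_0,\ \tau(W)<\infty\Bigr]\le C.
\]
An index that is not good has $o_{k-2}(\tau)^2>4M$. By the definition of $\Omega_0$, at least half of the indices in $(2^{i-1},2^i]$ are good whenever $2^{i-1}\ge k_0$. If also $2^i\le L$, they contribute at least $\frac14\exp(-CB_{2^i})$ to the sum. Together with \eqref{eq:half}, this proves \eqref{eq:key}.
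\end{proof}

\subsection{Proofs of the non-existence theorem and of the upper bound}\label{subsec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:curves}(i)]
Suppose that $\omega$-cut times exist with positive probability. Let $t$ be one, let $K$ be an integer for which \eqref{eq:class} holds, and let $u$ be the unit normal to the graph at $W_t$ pointing to the side of the future. Then $z_s:=\sgn(s-t)(W_s-W_t)$ satisfies
\[
\langle u,z_s\rangle\ge-K|z_s|\,\omega(|z_s|)
\]
for all $s$ near $t$. Choose a rational interval of length at most one that contains $t$ in its first half. If it is short enough, the inequality holds on it with $\widetilde\omega:=\min(K\omega,1/4)$ in place of $K\omega$. Brownian rescaling of this interval to $[0,1]$ preserves the inequality, because $\widetilde\omega$ is nondecreasing.

There are countably many choices of $K$ and of the interval. So, for some $K$, Proposition~\ref{prop:key} applies to $\widetilde\omega$ with $\varepsilon=0$ and $p>0$. For large $j$ we have $\overline\omega_j\le K\omega(2^{-\lceil j/2\rceil})$. Hence $B_k-2KA_k$ is bounded above, and \eqref{eq:key} gives $\sum_i\exp(-2CKA_{2^i})<\infty$. Cauchy's condensation test now yields \eqref{eq:test}.
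\end{proof}

For the random walk, we may assume that $2<\gamma\le3$. We may also assume that the covariance matrix is the identity, since $s_n$ is invariant under invertible linear maps. Interpolate $S$ linearly, and put $\widehat S_s:=S_{ns}/\sqrt n$.

The multidimensional strong approximation theorem~\cite{GZ} provides, for each $n$, a coupling with a standard Gaussian random walk $(S'_k)$ such that $\Ee\max_{k\le n}|S_k-S'_k|^\gamma\le Cn$. By Markov's inequality and Gaussian tail bounds between grid times, there is $a\in(0,1/4)$ such that, for large $n$, a coupling of $\widehat S$ and $W$ satisfies
\begin{equation}\label{eq:coupling}
\Pp\Bigl(\sup_{0\le s\le1}|\widehat S_s-W_s|>n^{-2a}\Bigr)\le n^{-2a}.
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:walk}]
If the two hulls are disjoint, a line separates them strictly. The path $\widehat S$ crosses this line at exactly one time $t$. Outside the event in \eqref{eq:coupling}, the path $W$ then has a cut at time $t$ for $\omega=0$ and $\varepsilon=2n^{-2a}$. The reversal $s\mapsto W_1-W_{1-s}$ exchanges cuts at $t$ and at $1-t$. Hence $s_n\le2p+n^{-2a}$, where $p=\Pp(\tau(W)<\infty)$.

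If $p>0$, then \eqref{eq:key} with $B_k=0$ gives $p(\log_2L-\log_2k_0-3)\le C$. The product $p\log_2k_0$ is bounded by an absolute constant, and $L\asymp\log n$. Thus $p\le C/\log\log n$.
\end{proof}

\section{Survival in twisted half-planes}\label{sec:twisted}

We now introduce the curves that will cut the path. Let $\mathcal A$ be the set of $C^1$ functions $\alpha:(0,\infty)\to\R$ that are constant on $[1,\infty)$ and satisfy $|\alpha(\rho)|\le1/10$ and $|\rho\alpha'(\rho)|\le1/10$. For $\alpha\in\mathcal A$, define the \emph{twisted half-plane}
\[
D_\alpha:=\{\rho\eee^{\ii\varphi}:\rho>0,\ \alpha(\rho)<\varphi<\alpha(\rho)+\pi\}.
\]
Its boundary is $\Gamma_\alpha:=\{s\eee^{\ii\alpha(|s|)}:s\in\R\}$, and the two sides of this curve are $D_\alpha$ and $-D_\alpha$. To keep the path off the curve, we also use the smaller domain
\[
D'_\alpha:=\{\rho\eee^{\ii\varphi}:\rho>0,\ \alpha(\rho)+\beta(\rho)<\varphi<\alpha(\rho)+\pi-\beta(\rho)\},\qquad\beta(\rho):=\frac\rho{100(1+\rho^2)}.
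\]
Each of these domains is the region above a graph with Lipschitz constant at most $1/4$. Consequently, for $D\in\{D_\alpha,D'_\alpha\}$ and $\delta>0$,
\begin{equation}\label{eq:lift}
\dist(z,D)\le\delta,\quad|\zeta-3\ii|\le1\quad\Longrightarrow\quad z+\delta\zeta\in D.
\end{equation}
All constants in this section are uniform over $\mathcal A$.

\subsection{A Gaussian starting point}
The next lemma measures the additional cost of respecting two different curves.

\begin{lemma}[Survival in two twisted half-planes]\label{lem:OU}
There are absolute constants $C$ and $c_0\in(0,1]$ such that, for $\alpha,\widetilde\alpha\in\mathcal A$ and $0<\delta\le\sqrt T$,
\[
\Pp\bigl(\dist(W_s,D_\alpha)\le\delta,\ \dist(W_s,D_{\widetilde\alpha})\le\delta\text{ for }0\le s\le T\bigr)
\le\frac{C\delta}{\sqrt T}\exp\Bigl(-c_0\int_\delta^{\sqrt T}|\alpha-\widetilde\alpha|\,\frac{\dint\rho}\rho\Bigr).
\]
\end{lemma}

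\begin{proof}
\emph{Reduction to a stationary process.}
Put $G:=D_\alpha\cap D_{\widetilde\alpha}$ and $\eta:=|\alpha-\widetilde\alpha|\le1/5$. Let $Z$ be independent of $W$ and have the standard Gaussian law $\gamma_2$ on $\R^2$. The process
\[
V_u:=\eee^{-u}\bigl(\delta Z+W_{\eee^{2u}-\delta^2}\bigr),\qquad u\ge\log\delta,
\]
is the stationary Ornstein--Uhlenbeck process with Dirichlet form $\int|\nabla f|^2\dint\gamma_2$. By \eqref{eq:lift} and independence, the probability in the lemma is at most
\begin{equation}\label{eq:OUevent}
\frac{\Pp\bigl(V_u\in\eee^{-u}G\text{ for }\log\delta\le u\le\log\sqrt T\bigr)}{\Pp(|Z-3\ii|\le1)}.
\end{equation}

\medskip
\emph{A radial inequality.}
Fix $u$, and put $\eta_u(\rho):=\eta(\eee^u\rho)$ and $b(u):=\int_1^\eee\eta_u(\rho)\rho^{-1}\dint\rho\le1$. We claim that, for $F\in C_c^\infty(0,\infty)$,
\begin{equation}\label{eq:radial}
\int_0^\infty\Bigl(F'^2+\bigl(1+\tfrac12\eta_u\bigr)\frac{F^2}{\rho^2}\Bigr)\rho\eee^{-\rho^2/2}\dint\rho\ge(1+c_0b(u))\int_0^\infty F^2\rho\eee^{-\rho^2/2}\dint\rho.
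\end{equation}
Write $F(\rho)=\rho\phi(\rho)$ and $\nu(\dint\rho):=\rho^3\eee^{-\rho^2/2}\dint\rho$. Integration by parts turns the left-hand side into
\[
\int\phi^2\dint\nu+\int\phi'^2\dint\nu+\frac12\int_0^\infty\eta_u\phi^2\rho\eee^{-\rho^2/2}\dint\rho,
\]
and the integral on the right-hand side is $\int\phi^2\dint\nu$. The measure $\nu$ is a multiple of the law of the norm of a standard Gaussian vector in $\R^4$, so it satisfies the Poincar\'e inequality. Also $\osc(\phi;[1,\eee])^2\le C\int\phi'^2\dint\nu$. These two facts give
\[
\int\phi^2\dint\nu\le C\int\phi'^2\dint\nu+C\min_{[1,\eee]}\phi^2.
\]
Multiplying by $b(u)$ proves \eqref{eq:radial}.

\medskip
\emph{The spectral bound.}
The set $\eee^{-u}G$ meets the circle of radius $\rho$ in an arc of angle $\pi-\eta_u(\rho)$. Let $0<h<1$, and enlarge each arc by $h/10$ at both ends. The resulting open set $G_{u,h}$ contains $\eee^{-u'}G$ for all $u'\in[u,u+h]$. For $f\in C_c^\infty(G_{u,h})$, Wirtinger's inequality gives, on each circle,
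\[
\int(\partial_\varphi f)^2\dint\varphi\ge(1+h)^{-2}\bigl(1+\tfrac12\eta_u(\rho)\bigr)\int f^2\dint\varphi.
\]
Applying \eqref{eq:radial} on each ray, we find that the bottom of the Dirichlet spectrum in $G_{u,h}$ is at least $(1+h)^{-2}(1+c_0b(u))$.

Now divide $[\log\delta,\log\sqrt T]$ into intervals $[u_i,u_i+h]$ of equal length. By the Markov property and stationarity, the numerator in \eqref{eq:OUevent} is at most the product of the $L^2(\gamma_2)$-norms of the killed semigroups. This product is at most $\exp(-(1+h)^{-2}\sum_ih(1+c_0b(u_i)))$. Letting $h\to0$ gives the bound
\[
\frac\delta{\sqrt T}\exp\Bigl(-c_0\int_{\log\delta}^{\log\sqrt T}b(u)\,\dint u\Bigr).
\]
By Fubini's theorem, the last integral is at least $\int_\delta^{\sqrt T}\eta(\rho)\rho^{-1}\dint\rho-1$.
\end{proof}

For $x>0$, we write
\[
\Theta(x)=\Theta_{\alpha,\widetilde\alpha}(x):=\exp\Bigl(-c_0\int_{\min(x,1)}^1|\alpha-\widetilde\alpha|\,\frac{\dint\rho}\rho\Bigr).
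\]
This function is nondecreasing and satisfies
\begin{equation}\label{eq:doubling}
\Theta(y)\le(y/x)\,\Theta(x),\qquad y\ge x.
\end{equation}

\subsection{One-sided estimates}
For a single domain we need upper and lower bounds that match. They come from the distortion inequalities of Ahlfors and Warschawski; see \cite{Warschawski} and \cite[Chapter~V]{Evgrafov}. We use them in the following form. Let $m,\vartheta$ be $C^1$ functions on $\R$ with $|m'|,|\vartheta'|\le1$ and $3\le\vartheta\le\pi$. Let $F$ map the strip $\{x+\ii y:|y-m(x)|<\vartheta(x)/2\}$ conformally onto $\{0<\operatorname{Im}w<\pi\}$, preserving both ends. Then, for points $w_1,w_2$ of the strip with real parts $x_1\le x_2$,
\[
\int_{x_1}^{x_2}\frac\pi\vartheta\,\dint x-C\le\operatorname{Re}\bigl(F(w_2)-F(w_1)\bigr)\le\int_{x_1}^{x_2}\frac\pi\vartheta\Bigl(1+m'^2+\frac{\vartheta'^2}{12}\Bigr)\dint x+C,
\]
with an absolute constant $C$.

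Apply this to $\log D'_\alpha$, for which $m(x)=\alpha(\eee^x)+\pi/2$ and $\vartheta(x)=\pi-2\beta(\eee^x)$. The function $f_\alpha:=\exp\circ F\circ\log$ maps $D'_\alpha$ onto the upper half-plane. Put
\[
H_\alpha(r):=|f_\alpha(\ii r\eee^{\ii\alpha(r)})|,\qquad g_\alpha(r):=H_\alpha(r)/r,
\]
and normalize $f_\alpha$ by $H_\alpha(1)=1$. By Carath\'eodory's kernel theorem, $H_\alpha(r)$ depends continuously on $\alpha$. Since $\pi/\vartheta-1$ and $\vartheta'^2$ are integrable over $\R$, we obtain $|f_\alpha(z)|\asymp H_\alpha(|z|)$ and
\begin{equation}\label{eq:g}
c\le\frac{g_\alpha(R)}{g_\alpha(r)}\le C\exp\Bigl(2\int_r^R(\rho\alpha'(\rho))^2\,\frac{\dint\rho}\rho\Bigr)\le C\sqrt{\frac Rr},\qquad0<r\le R.
\end{equation}
Because $\alpha$ is constant on $[1,\infty)$, it follows that $|f_\alpha(z)|\le C|z|$ throughout $D'_\alpha$.

From now on $n$ is large and $\delta:=n^{-1/2}$. We treat two settings together.
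\begin{itemize}
\item[(B)] Here $\widehat S:=W$, $\alpha\in\mathcal A$, and $a:=1/2$. The target set is $\mathbb D_\alpha:=\{z:\dist(z,D'_\alpha)\le\delta\}$, and $H_\alpha,g_\alpha$ are as above.
\item[(RW)] Here $\widehat S$ is the rescaled walk, $\alpha\in\mathcal A$ is constant, and $a$ is as in \eqref{eq:coupling}. The target set is the open half-plane $\mathbb D_\alpha:=D_\alpha$. We put $H_\alpha(r):=r$ and $g_\alpha:=1$, and constants may depend on the law of $\xi_1$.
\end{itemize}
For integers $0\le m\le n$, define
\[
\mathcal E_\alpha(m):=\{\widehat S_s\in\mathbb D_\alpha\text{ for }0<s\le m/n\},\qquad q_\alpha(m):=\frac{H_\alpha(\delta)}{H_\alpha(\delta\sqrt{m+1})}.
\]

\begin{lemma}[Survival estimates]\label{lem:onesided}
In both settings, for $0\le m\le n$ and $x\ge n^{-a}$,
\begin{gather}
\Ee\Bigl[1+\frac{|\widehat S_{m/n}|^2}{\delta^2(m+1)};\ \mathcal E_\alpha(m)\Bigr]\le Cq_\alpha(m),\label{eq:up}\\
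\Pp(\mathcal E_\alpha(n))\ge cH_\alpha(\delta),\label{eq:low}\\
\Pp\bigl(\dist(\widehat S_s,D_\alpha)\le x,\ \dist(\widehat S_s,D_{\widetilde\alpha})\le x\text{ for }0\le s\le1/6\bigr)\le Cx\Theta(x).\label{eq:two}
\end{gather}
\end{lemma}

\begin{proof}
We omit the subscript $\alpha$ where possible. The first two steps include the bound
\begin{equation}\label{eq:up0}
\Pp(\mathcal E(m))\le Cq(m).
\end{equation}

\emph{Setting (RW).}
Put $p_m:=\Pp(\mathcal E(m))$. Sparre Andersen's identity~\cite[Section~XII.7]{Feller} states that
\[
\sum_{m\ge0}p_mz^m=\exp\Bigl(\sum_{m\ge1}\frac{z^m}m\,\Pp(S_m\in D_\alpha)\Bigr),\qquad0\le z<1.
\]
The Berry--Esseen inequality gives $|\Pp(S_m\in D_\alpha)-1/2|\le Cm^{1-\gamma/2}$, uniformly in $\alpha$. Hence the series is $\asymp(1-z)^{-1/2}$. Since $p_m$ is nonincreasing, the choice $z=1-1/(m+1)$ proves \eqref{eq:up0}. The choice $z=1-1/(Kn)$ then gives $c\sqrt{Kn}\le C\sqrt n+Knp_n$. For a large constant $K$, this is \eqref{eq:low}.

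\medskip
\emph{The upper bound in setting (B).}
Let $m\ge1$ and $T:=m/n$. On $\mathcal E(m)$, the path $3\ii\delta+W$ stays in $D'_\alpha$ until time $T$, by \eqref{eq:lift}. Let $\sigma_R$ be the first time its modulus is at least $R$. Brownian motion started at $w$ in the upper half-plane reaches modulus $R'$ before leaving the half-plane with probability at most $C|w|/R'$. By conformal invariance and \eqref{eq:g},
\[
\Pp(\sigma_R\text{ precedes the exit from }D'_\alpha)\le CH(\delta)/H(R),\qquad R>0.
\]
Put $R_i:=2^{-i}\sqrt T$, and let $i\ge0$ be the least index with $\sigma_{R_i}\le T/(i+1)$. It exists because $\sigma_R=0$ for small $R$. If $i\ge1$, then after $\sigma_{R_i}$ the path stays in the disc of radius $R_{i-1}$ for a time at least $T/(i(i+1))$. This has conditional probability at most $C\exp(-c4^i/i^2)\le C8^{-i}$. Therefore, by \eqref{eq:g},
\[
\Pp(\mathcal E(m))\le C\sum_{i\ge0}8^{-i}\frac{H(\delta)}{H(R_i)}\le\frac{CH(\delta)}{H(\sqrt T)}\le Cq(m).
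\]

\medskip
\emph{The second moment.}
In either setting, split the first $m\ge1$ steps at the indices $1,2,4,\ldots$. The increment starting at index $2^j<m$ has second moment at most $C\delta^22^j$ and is independent of $\mathcal E(2^j)\supseteq\mathcal E(m)$. By \eqref{eq:up0} and \eqref{eq:g}, its $L^2$-norm on $\mathcal E(m)$ is at most
\[
C\delta2^{j/2}q(2^j)^{1/2}\le C\delta2^{j/2}(m/2^j)^{3/8}q(m)^{1/2}.
\]
The first step obeys the bound for $j=0$. Summing over $j$ gives $C\delta\sqrt{mq(m)}$, and \eqref{eq:up} follows.

\medskip
\emph{The lower bound in setting (B).}
Let $z:=f_\alpha^{-1}(\ii c_1H(\delta))$, where the constant $c_1>0$ is so small that $|z|\le\delta$. The harmonic function $\operatorname{Im}f_\alpha$ vanishes on $\partial D'_\alpha$ and is bounded by $C|\cdot|$. If $z+W$ stays in $D'_\alpha$ until time $1$, then $\mathcal E(n)$ occurs. Optional stopping, the Cauchy--Schwarz inequality and \eqref{eq:up} give
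\[
c_1H(\delta)\le C\,\Ee[\delta+|W_1|;\ \mathcal E(n)]\le C\sqrt{H(\delta)\,\Pp(\mathcal E(n))}.
\]
This proves \eqref{eq:low}.

\medskip
\emph{Two domains.}
The bound \eqref{eq:two} is trivial for $x\ge1/6$. For smaller $x$, it follows from Lemma~\ref{lem:OU} in setting (B). In setting (RW), that lemma and \eqref{eq:coupling} give the bound $Cx\Theta(2x)+n^{-2a}$. By \eqref{eq:doubling}, we have $\Theta(2x)\le2\Theta(x)$ and $n^{-2a}\le x^2\le x\Theta(x)$.
\end{proof}

\section{Second moments and existence of cuts}\label{sec:second}

We average over a random choice of the curve. Random straight lines give the lower bound for random walks. Adding independent bumps on all dyadic scales gives the cutting curves.

\subsection{A second-moment bound}
For an integer $k\in[n/3,2n/3]$, define
\[
\mathcal F(k,\alpha):=\bigl\{\sgn(s-k/n)(\widehat S_s-\widehat S_{k/n})\in\mathbb D_\alpha\text{ for all }s\in[0,1]\setminus\{k/n\}\bigr\}.
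\]
Let $\mu$ be a probability measure on the functions $\alpha$ allowed in the setting at hand, and put
\[
\mathcal N_n:=\frac1n\sum_{n/3\le k\le2n/3}\int\frac{\ind_{\mathcal F(k,\alpha)}}{H_\alpha(\delta)^2}\,\mu(\dint\alpha),
\qquad
\Xi(x):=\iint\frac{\Theta_{\alpha,\widetilde\alpha}(x)}{g_\alpha(x)g_{\widetilde\alpha}(x)^2}\,\mu(\dint\alpha)\mu(\dint\widetilde\alpha).
\]

\begin{proposition}[Lower bound for the probability of a cut]\label{prop:second}
Put $J_m:=\max(m,\lceil n^{1-2a}\rceil)$ and $x_m:=\sqrt{J_m/n}$. In both settings,
\begin{equation}\label{eq:second}
\Pp(\mathcal N_n>0)\ge c\Bigl(\sum_{m=0}^n\frac{\Xi(x_m)}{m+1}\Bigr)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
The processes $\widehat S_{k/n+s}-\widehat S_{k/n}$ and $\widehat S_{k/n}-\widehat S_{k/n-s}$ are independent and, on their time intervals, distributed as $\widehat S$. Thus \eqref{eq:low} gives $\Ee\mathcal N_n\ge c$.

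Consider two admissible indices $k\le l=k+m$. Abbreviate $J:=J_m$, $x:=x_m$, and $y:=\delta\sqrt{m+1}$. We claim that
\begin{equation}\label{eq:twopoint}
\Pp\bigl(\mathcal F(k,\alpha)\cap\mathcal F(l,\widetilde\alpha)\bigr)\le CH_\alpha(\delta)\cdot\frac{H_\alpha(\delta)}{H_\alpha(y)}\cdot\frac{H_{\widetilde\alpha}(\delta)}{H_{\widetilde\alpha}(y)}\cdot\frac{H_{\widetilde\alpha}(\delta)}{H_{\widetilde\alpha}(x)}\cdot x\Theta(x).
\end{equation}
Suppose first that $J\le n/6$. The intersection imposes survival events on four disjoint blocks of steps:
\begin{itemize}
\item $\mathcal E_\alpha(k)$, read backward from $k$;
\item $\mathcal E_\alpha(\lfloor m/2\rfloor)$, read forward from $k$;
\item $\mathcal E_{\widetilde\alpha}(\lfloor m/2\rfloor)$, read backward from $l$;
\item $\mathcal E_{\widetilde\alpha}(J)$, read forward from $l$.
\end{itemize}
Put $R:=|\widehat S_{l/n}-\widehat S_{k/n}|+|\widehat S_{(l+J)/n}-\widehat S_{l/n}|$. The increment process after time $(l+J)/n$ must stay within $x+R$ of both $D_\alpha$ and $D_{\widetilde\alpha}$ for a time at least $1/6$. By \eqref{eq:two} and \eqref{eq:doubling}, this has conditional probability at most $Cx\Theta(x)(1+R^2/x^2)$.

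The quantity $R$ is at most the sum of the displacements over the last three blocks and, for odd $m$, over one further independent step. Each of these pieces has at most $J$ steps. Applying \eqref{eq:up} to the four independent blocks proves \eqref{eq:twopoint}. If $J>n/6$, we replace the fourth event by $\mathcal E_{\widetilde\alpha}(n-l)$ and use $x\Theta(x)/H_{\widetilde\alpha}(x)\ge c$.

In setting (B) we have $y\asymp x$, and in setting (RW) we have $g_\alpha=1$. In both cases $H_\alpha(y)\asymp yg_\alpha(x)$. Dividing \eqref{eq:twopoint} by $H_\alpha(\delta)^2H_{\widetilde\alpha}(\delta)^2$ and summing gives
\[
\Ee\mathcal N_n^2\le\frac Cn\sum_{m=0}^n\frac{\Xi(x_m)}{\delta^2(m+1)}=C\sum_{m=0}^n\frac{\Xi(x_m)}{m+1}.
\]
It remains to use $\Pp(\mathcal N_n>0)\ge(\Ee\mathcal N_n)^2/\Ee\mathcal N_n^2$.
\end{proof}

\subsection{Proof of the lower bound for random walks}\label{subsec:walklower}

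\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:walk}]
In setting (RW), let $\alpha$ be a constant distributed uniformly on $[-1/20,1/20]$. Then $\Xi(x)\le C/(1+\log(1/x))$ for $0<x\le1$. The terms with $m\le n^{1-2a}$ contribute at most $C$ to the sum in \eqref{eq:second}. The others contribute at most
\[
C\sum_{m=1}^n\frac1{m(1+\log(n/m))}\le C\log\log n.
\]
On $\mathcal F(k,\alpha)$, the points $S_{k+1},\ldots,S_n$ lie in the open half-plane $S_k+D_\alpha$, and $S_0,\ldots,S_k$ lie in its complement. Hence $s_n\ge\Pp(\mathcal N_n>0)\ge c/\log\log n$.
\end{proof}

\subsection{Proof of the existence of cutting curves}\label{subsec:existence}

\begin{proof}[Proof of Theorem~\ref{thm:curves}(ii)]
\emph{The random curves.}
Put $\omega_j:=\omega(2^{-j})$. Fix a smooth function $\chi\not\equiv0$ with compact support in $(1,2)$. For $\theta\in[-1/20,1/20]$ and $\sigma_j\in\{0,1\}$, define
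\begin{equation}\label{eq:family}
\alpha(\rho):=\theta+\kappa\sum_{j\ge j_0}\sigma_j\omega_j\chi(2^j\rho).
\end{equation}
The constant $\kappa$ is chosen below. We then take $j_0\ge1$ so large that $\kappa\omega_{j_0}$ is smaller than a sufficiently small constant depending only on $\chi$. In particular, $\alpha\in\mathcal A$.

Every such $\Gamma_\alpha$ is a $C^{1,\omega}$-graph. To see this, put $z(s):=s\eee^{\ii\alpha(|s|)}$. With constants depending on $\kappa$,
\[
|z'(s)-\eee^{\ii\theta}|\le C\omega(|s|),\qquad|z''(s)|\le C\omega(|s|)/|s|,\qquad s\ne0.
\]
If $|s-s'|\ge\frac12\max(|s|,|s'|)$, use the first bound. Otherwise use the second, together with the fact that $\omega(r)/r$ is nonincreasing. In both cases $|z'(s)-z'(s')|\le C\omega(|s-s'|)$. Since $\operatorname{Re}z'\ge1/2$, reparametrizing by the real part gives \eqref{eq:class}.

\medskip
\emph{A uniform bound on the second moment.}
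Let $\mu$ be the law of \eqref{eq:family} when $\theta$ and all the $\sigma_j$ are independent and uniformly distributed. The functions $1$ and $\chi$ are linearly independent on $[1,2]$, so $\int_1^2|x+y\chi(\rho)|\rho^{-1}\dint\rho\ge c(|x|+|y|)$ for all real $x,y$. Consequently, for two members of the family and $k\ge1$,
\[
\int_{2^{-k}}^1|\alpha-\widetilde\alpha|\,\frac{\dint\rho}\rho\ge ck|\theta-\widetilde\theta|+c\kappa\sum_{j=j_0}^k\omega_j|\sigma_j-\widetilde\sigma_j|.
\]
We average using $(1+\eee^{-y})/2\le\eee^{-y/4}$ for $0\le y\le1$, and bound $1/g_\alpha$ and $1/g_{\widetilde\alpha}$ by \eqref{eq:g}. For $2^{-k-1}<x\le2^{-k}$, this gives
\[
\Xi(x)\le\frac Ck\exp\Bigl(-2c_2\kappa\sum_{j=j_0}^k\omega_j+C\kappa^2\sum_{j=j_0}^k\omega_j^2\Bigr)\le\frac Ck\exp\Bigl(-c_2\kappa\sum_{j=j_0}^k\omega_j\Bigr).
\]
Here $c_2>0$ and $C$ depend only on $\chi$, and the second inequality holds by the choice of $j_0$.

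Choose $\kappa:=\lambda/c_2$, with $\lambda$ as in \eqref{eq:test}. In setting (B), the indices $m$ for which $x_m$ lies in a given dyadic interval satisfy $\sum1/(m+1)\le C$. Hence, with constants independent of $n$,
\[
\sum_{m=0}^n\frac{\Xi(x_m)}{m+1}\le C+C\sum_{k=1}^\infty\frac{\eee^{-\lambda A_k}}k<\infty.
\]
Proposition~\ref{prop:second} now gives $\Pp(\mathcal N_n>0)\ge c$ for all large $n$.

\medskip
\emph{Passage to the limit.}
By Fatou's lemma, with probability at least $c$ we have $\mathcal N_n>0$ for infinitely many $n$. For each such $n$, choose $k_n$ and $\alpha_n$ of the form \eqref{eq:family} for which $\mathcal F(k_n,\alpha_n)$ occurs. The family \eqref{eq:family} is compact for uniform convergence. Along a subsequence, therefore, $k_n/n\to t\in[1/3,2/3]$ and $\alpha_n\to\alpha$ uniformly, with $\alpha$ in the same family. By continuity of $W$,
\[
\sgn(s-t)(W_s-W_t)\in\overline{D'_\alpha}\subseteq D_\alpha\cup\{0\},\qquad0\le s\le1.
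\]
Thus the graph $W_t+\Gamma_\alpha$ meets $W[0,1]$ only in $W_t$, and has $W[0,t]$ and $W[t,1]$ on opposite sides.

Finally, concavity of $\omega$ implies that dilations preserve the class of $C^{1,\omega}$-graphs. By Brownian scaling, the construction produces an $\omega$-cut time inside any given interval with probability at least $c$, using only the increments on that interval. Every rational interval contains infinitely many disjoint subintervals. By independence, it almost surely contains an $\omega$-cut time.
\end{proof}

\end{document}
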